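\documentclass[12pt,twoside]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Sym}{\operatorname{Sym}}

\title{Branched covers of curves with prescribed syzygy bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $Y$ be a smooth complex projective curve of any genus and let $d\geqslant 4$. We determine which tuples of vector bundles on $Y$ are, up to twist, the Tschirnhausen bundle and the syzygy bundles of a simply branched cover of degree $d$. Apart from the known relations on determinants and duals, the only obstruction is a parity condition when $d\equiv 2 \pmod 4$.
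\end{abstract}

\maketitle

\section{Introduction}

Much of what is known about branched covers comes from the vector bundles that they induce on the base. The first of these is the Tschirnhausen bundle $E=(f_*\OO_X/\OO_Y)^\vee$ of a cover $f:X\to Y$, which Miranda \cite{Mir} used to describe triple covers. Further bundles appear in degree $d\geqslant 4$. Building on Schreyer's work over $\PP^1$ \cite{Sch}, Casnati and Ekedahl \cite{CE} embedded $X$ in the projective bundle $\pi:\PP(E)\to Y$ and found a canonical resolution
\begin{multline*}\tag{1}
0\to \pi^*\det E(-d)\to \pi^*N_{d-3}(-d+2)\to\cdots\\
\cdots\to \pi^*N_1(-2)\to \OO_{\PP(E)}\to \OO_X\to 0.
\end{multline*}
The vector bundles $N_i$ are the syzygy bundles of $f$. Since $N_{d-2-i}\cong N_i^\vee\otimes\det E$, it is enough to consider those with $i\leqslant \ell$, where $\ell=\lfloor (d-2)/2\rfloor$.

\medskip

A basic problem is to decide which bundles arise from covers. Some positivity is needed, so the problem is best posed up to twist. For $E$ alone it was solved by Deopurkar and Patel \cite{DP}: on a smooth projective curve, every vector bundle becomes the Tschirnhausen bundle of a smooth cover after tensoring with a line bundle of large degree. The syzygy bundles, on the other hand, are tied to $E$ by certain relations. In order to state them, set
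\[
r_i=\frac{i(d-2-i)}{d-1}\binom{d}{i+1},\qquad m_i=(d-2-i)\binom{d-2}{i-1}.
\]

\begin{definition}\label{admissible}
Let $E,N_1,\dots,N_\ell$ be vector bundles on $Y$ of ranks $d-1,r_1,\dots,r_\ell$. They form an admissible system if
\begin{enumerate}
\item $\det N_i\cong(\det E)^{\otimes m_i}$ for $1\leqslant i\leqslant \ell$.
\item When $d$ is even, $N_\ell$ carries a nondegenerate $(-1)^\ell$-symmetric form with values in $\det E$.
\item When $d\equiv 2\pmod 4$, this form has a Lagrangian subbundle of even degree.
\end{enumerate}
The twist of the system by a line bundle $L$ consists of the bundles $E\otimes L^{d}$ and $N_i\otimes L^{(d-1)(i+1)}$.
\end{definition}

Conditions (1) and (2) reflect familiar properties of the resolution, and the exponents in the twist are chosen so as to preserve them. In degrees four and five, the structure theorems of \cite{CE} and \cite{Cas} show that every admissible system has a twist that comes from a cover. No such theorem is available for $d\geqslant 6$. In that range, previous work has centered on the bundles of a general cover. Their splitting type over $\PP^1$ was studied by Bujokas and Patel \cite{BP} and by Bopp and Hoff \cite{BH}. Castryck, Vermeulen and Zhao \cite{CVZ} related the syzygy bundles over $\PP^1$ to representations of $S_d$, and Landesman and Litt \cite{LL} studied the stability of the bundles attached to representations on a general curve of large genus.

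\medskip

To our knowledge, it was not known for any $d\geqslant 6$ which syzygy bundles can occur. We settle this problem for all degrees and all base curves.

\begin{theorem}\label{main}
Let $Y$ be a smooth connected complex projective curve, let $d\geqslant 4$, and let $E,N_1,\dots,N_\ell$ be vector bundles on $Y$ of ranks $d-1,r_1,\dots,r_\ell$. The following are equivalent.
\begin{enumerate}
\item[(a)] The system $(E,N_1,\dots,N_\ell)$ is admissible.
\item[(b)] Its twist by some line bundle is the system of Tschirnhausen and syzygy bundles of a smooth, simply branched cover of $Y$ of degree $d$.
\item[(c)] Its twist by every line bundle of sufficiently large degree is the system of a smooth, connected, simply branched cover of $Y$ of degree $d$.
\end{enumerate}
\end{theorem}

No stability or generality is assumed, either of the bundles or of $Y$. Forgetting the $N_i$ recovers the theorem of Deopurkar and Patel in degree $d\geqslant 4$. Keeping a single syzygy bundle instead gives:

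\begin{theorem}\label{single}
Let $Y$ be as above and let $1\leqslant i<(d-2)/2$. A vector bundle $F$ of rank $r_i$ on $Y$ is, up to tensoring with a line bundle, the $i$-th syzygy bundle of a smooth, connected, simply branched cover of degree $d$ if and only if $\gcd(r_i,m_i)$ divides $\deg F$.
\end{theorem}

The proof treats the whole system as one principal bundle, and changes it by grafting small copies of covers of $\PP^1$ onto a given cover. The idea of attaching rational tails in order to gain deformations of a bundle is taken from \cite{DP}, and the use of covers of genus one from \cite{BP}. The main new step is to show that the grafts move the principal bundle in every direction. This is reduced to Marin's description \cite{Mar} of the Lie algebra generated by the transpositions.

The twist in Theorem \ref{main} has to grow with the instability of the bundles (see Subsection \ref{examples}). Our argument does not bound it explicitly, so we leave the following open.

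\begin{question}
Fix $d$ and the genus of $Y$. Does Theorem \ref{main} \textup{(c)} hold as soon as $\deg L$ exceeds a linear function of the largest absolute value of a Harder--Narasimhan slope of $E,N_1,\dots,N_\ell$?
\end{question}

\section{Notation and conventions}

The ground field is $\C$, and we identify algebraic and holomorphic bundles on projective curves. From now on a cover of $Y$ is a finite morphism $X\to Y$ of degree $d$, with $X$ smooth but possibly disconnected, whose monodromy at each branch point is a transposition. We write $\PP(E)=\operatorname{Proj}\Sym E$. A frame of a principal bundle $P$ is a local section, and $\ad P$ is its adjoint bundle. If $\mu$ is a semisimple endomorphism with integer eigenvalues, $t\mapsto t^\mu$ is the corresponding cocharacter. For a connected group $G$, the topological type of a $G$-bundle on $Y$ is an element of $\pi_1(G)$, which we call its class. A subbundle is Lagrangian if it equals its own orthogonal.

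\section{Preliminaries}

The goal of this section is to restate Theorem \ref{main} in terms of principal bundles. We begin with a single fiber.

\subsection{Syzygies of $d$ points.}
Let $V_0\subseteq\C^d$ be the standard representation of $S_d$. The coordinate functionals give $d$ points in general position in $\PP(V_0)$. Their homogeneous coordinate ring $R$ is Gorenstein, with a resolution of the shape (1). For $1\leqslant i\leqslant \ell$ set
\[
V_i=\operatorname{Tor}_i^{\Sym V_0}(R,\C)_{i+1}.
\]
These representations are known \cite{Wil,CVZ}, and the computation is short.

\begin{lemma}\label{specht}
The representation $V_i$ is irreducible, with partition $(d-1-i,2,1^{i-1})$. It has dimension $r_i$, and the $(-1)$-eigenspace of a transposition has dimension $m_i$. If $d$ is even, there is a nondegenerate $(-1)^\ell$-symmetric equivariant form $\beta:V_\ell\otimes V_\ell\to\operatorname{sgn}$.
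\end{lemma}
\begin{proof}
Let $I_j$ be induced from the $j$-th exterior power of the standard representation of $S_{d-1}$. Then $\wedge^jV_0\otimes\C^d\cong I_j\oplus I_{j-1}$. We have $R_1=V_0$ and $R_k=\C^d$ for $k\geqslant 2$, and $V_i$ is the only homology of the Koszul complex of $R$ in degree $i+1$. Taking Euler characteristics, we find
\[
[V_i]=[I_i]-[\wedge^iV_0]-[\wedge^{i+1}V_0].
\]
The branching rule gives the partition, and the same formula gives both dimensions. The form $\beta$ is the product of the Tor algebra, which is graded commutative and satisfies Poincar\'e duality \cite{AG}, with top piece $\det V_0=\operatorname{sgn}$.
\end{proof}

We record that $(i+1)r_i=dm_i$, and that $m_\ell$ is even if $d\equiv 2\pmod 4$. It follows that twisting preserves admissibility.

\subsection{The structure group.}
Let $G$ be the group of tuples $(g_0,\dots,g_\ell)\in\prod_i \operatorname{GL}(V_i)$ such that $\det g_i=(\det g_0)^{m_i}$ for $i\geqslant 1$ and, if $d$ is even,
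\[
\beta(g_\ell v,g_\ell w)=\det(g_0)\,\beta(v,w).
\]
Let $\g$ be its Lie algebra. The kernel $G'$ of $\det g_0$ is the product of the groups $\operatorname{SL}(V_i)$, except that the last factor is $\operatorname{Sp}(V_\ell)$ if $d\equiv 0\pmod 4$ and $\operatorname{SO}(V_\ell)$ if $d\equiv 2\pmod 4$.

For a transposition $\tau$, let $\varpi_\tau=(1-\tau)/2$, acting on $\bigoplus_iV_i$. Then $t^{\varpi_\tau}$ is a cocharacter of $G$ with determinant $t$ on $V_0$, and $(-1)^{\varpi_\tau}=\tau$. Thus $G$ is connected and reductive, and it contains $S_d$. Since $\varpi_\tau$ is a projector, the eigenvalues of $\ad\varpi_\tau$ lie in $\{-1,0,1\}$.

Let $\zeta\in\g$ act as $d$ on $V_0$ and as $(d-1)(i+1)$ on $V_i$ for $i\geqslant 1$. The image $Z$ of $t^\zeta$ is the connected center of $G$. We denote by $P\otimes L$ the twist of a $G$-bundle $P$ by a line bundle $L$ through $t^\zeta$. Twisting changes neither $P/Z$ nor $\ad P$.

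\begin{theorem}[Marin {\cite[Th\'eor\`eme A]{Mar}}]\label{marin}
The derived algebra of the Lie subalgebra of $\C[S_d]$ generated by the transpositions maps isomorphically onto
\[
\mathfrak{sl}(V_0)\times\prod_{\lambda\neq\lambda'}\mathfrak{sl}(V_\lambda)\times\prod_{\lambda=\lambda'}\mathfrak{osp}(V_\lambda).
\]
Here $\lambda$ runs over the partitions of $d$ that are not hooks, taken up to conjugation $\lambda\mapsto\lambda'$, and $\mathfrak{osp}(V_\lambda)$ is the Lie algebra of the form $V_\lambda\otimes V_\lambda\to\operatorname{sgn}$.
\end{theorem}

\begin{lemma}\label{generate}
The elements $\varpi_\tau$ generate the Lie algebra $\g$.
\end{lemma}
\begin{proof}
The partitions in Lemma \ref{specht} are not hooks, and conjugation replaces $i$ with $d-2-i$. By Theorem \ref{marin}, the subalgebra generated by the $\varpi_\tau$ contains $\operatorname{Lie}G'$. This has codimension one in $\g$ and does not contain $\varpi_\tau$.
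\end{proof}

The $\varpi_\tau$ are conjugate, so they define the same element $c\in\pi_1(G)$. We call a $G$-bundle $P$ admissible if its class is a multiple of $c$. We write $\VV_i(P)$ for the vector bundle associated to $P$ and $V_i$.

\begin{lemma}\label{dictionary}
A system is admissible if and only if it is isomorphic to $(\VV_0(P)^\vee,\dots,\VV_\ell(P)^\vee)$ for an admissible $G$-bundle $P$.
\end{lemma}
\begin{proof}
A $G$-bundle amounts to a system together with isomorphisms as in (1) and a form as in (2) of Definition \ref{admissible}. For even $d$, the isomorphism for $N_\ell$ must be the Pfaffian of the form in the symplectic case, and a square root of its determinant in the orthogonal case. If $d\not\equiv 2\pmod 4$, then $G'$ is simply connected and $c$ generates $\pi_1(G)$, so there is nothing more to show.

Let $d\equiv 2\pmod 4$, so that $\pi_1(G)=\Z c\oplus\Z/2$. Fix $\tau$. Its $(-1)$-eigenspace $\Lambda_0\subseteq V_\ell$ is Lagrangian. Choose a maximal torus of $G$ containing $t^{\varpi_\tau}$, and send a cocharacter to the sum of its weights on $\Lambda_0$ modulo two. This kills the coroots, so it defines a homomorphism $w:\pi_1(G)\to\Z/2$. It is nontrivial on $\pi_1(\operatorname{SO}(V_\ell))$, and $w(c)=0$ because $m_\ell$ is even. Hence $\ker w=\Z c$.

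Every $G$-bundle $P$ on a curve reduces to a Borel subgroup \cite{DS}, and therefore to the stabilizer of $\Lambda_0$. Such a reduction gives a Lagrangian subbundle of $\VV_\ell(P)$, whose degree modulo two is the value of $w$ on the class of $P$. Conversely, any given Lagrangian subbundle comes from such a reduction for one of the two choices of the square root. Finally, passing from $\VV_\ell(P)$ to its dual is a twist by a line bundle, and does not affect the parity of the degree of a subbundle of even rank.
\end{proof}

\subsection{The principal bundle of a cover.}
Let $f:X\to Y$ be a cover. Away from the branch points, the orderings of the sheets form an $S_d$-torsor, which induces a $G$-bundle. We refer to the local orderings as flat frames. Let $z$ be a coordinate centered at a branch point, and let $e$ be a multivalued flat frame with monodromy $\tau$. Then
\[
e\cdot z^{\varpi_\tau/2}
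\]
is single valued. Declaring it to be a frame extends the bundle across the branch point, independently of the choices. We denote the resulting $G$-bundle on $Y$ by $P(X)$, and we abbreviate $\VV_i(P(X))$ to $\VV_i(X)$. These bundles vary holomorphically with the branch points.

For $Y=\PP^1$, the next statement is due to Castryck, Vermeulen and Zhao \cite{CVZ}.

\begin{lemma}\label{syzygy}
The Tschirnhausen bundle of $f$ is $\VV_0(X)^\vee$, and its $i$-th syzygy bundle is $\VV_i(X)^\vee$ for $1\leqslant i\leqslant \ell$.
\end{lemma}
\begin{proof}
Representations of $S_d$ are self-dual, so $\VV_i(X)^\vee$ is the sheaf of those sections of the flat bundle with fiber $V_i$ that grow at most like $|z|^{-1/2}$ at the branch points.

The bundle $E$ is the kernel of the trace $f_*\omega_{X/Y}\to\OO_Y$, and the embedding $X\subseteq\PP(E)$ is given by $f^*E\to\omega_{X/Y}$ \cite{CE}. At a branch point, $E$ has a basis consisting of $\epsilon=z^{-1/2}v$, where $v$ spans the $(-1)$-eigenspace of $\tau$ on $V_0$, and of a basis of $V_0^\tau$. This proves the first claim. As sections of $\omega_{X/Y}$, the elements of $V_0^\tau$ vanish at the ramification point, while $\epsilon$ does not.

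Computing Tor by the Koszul complex identifies $N_i$ with the sheaf of Koszul cycles in $\wedge^{i-1}E\otimes\Sym^2E$ that lie in $\wedge^{i-1}E\otimes N_1$. This subsheaf is saturated, and away from the branch points it is the flat bundle with fiber $V_i$. Let $W_j\subseteq \wedge^{i-1}V_0\otimes\Sym^2V_0$ be the part of degree $j$ in $v$. Near the branch point,
\[
\wedge^{i-1}E\otimes\Sym^2E=\bigoplus_{j=0}^3 z^{-j/2}\,W_j\otimes\OO_Y.
\]
This contains all sections that grow at most like $|z|^{-1/2}$, so $\VV_i(X)^\vee\subseteq N_i$.

For the other inclusion, let $\sum_j z^{-j/2}\gamma_j(z)$ be a section of $N_i$. We must show that $\gamma_2(0)=\gamma_3(0)=0$. The quadrics in $N_1$ vanish at the ramification point, so at $z=0$ they have no term $\epsilon^2$. Thus $\gamma_3(0)=0$, and $\gamma_2(0)$ corresponds to an element $\sum_s(\epsilon\wedge a_s)\otimes\epsilon b_s$, where $a_s$ and $b_s$ do not involve $\epsilon$. The Koszul differential of this element vanishes. Its terms with no $\epsilon$ in the exterior factor add up to $\sum_s a_s\otimes\epsilon^2b_s$. Hence $\gamma_2(0)=0$ as well.
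\end{proof}

\begin{lemma}\label{necessary}
The bundle $P(X)$ is admissible for every cover $X$.
\end{lemma}
\begin{proof}
Let $\widehat G\to G$ be the connected covering group with fundamental group $\Z c$. The cocharacters $t^{\varpi_\tau}$ lift uniquely to $\widehat G$. Let $\hat\tau$ be the value of the lift at $t=-1$. Then $\hat\tau^2=1$, and by uniqueness $\hat\tau_1\hat\tau_2\hat\tau_1$ is the element attached to $\tau_1\tau_2\tau_1$. These relations imply the Coxeter relations, so $S_d$ lifts to $\widehat G$. The construction of $P(X)$ may therefore be carried out with $\widehat G$ in place of $G$.
\end{proof}

\section{The low degree case}

We briefly explain why the existence problem is easy in degrees four and five, and what goes wrong afterwards. Nothing in this section is used in the proof.

Let $(E,N_1)$ be an admissible system with $d=4$. By \cite{CE}, covers with these bundles are cut out in $\PP(E)$ by pencils of conics, that is, by sections of
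\[
\Sym^2E\otimes N_1^\vee.
\]
Twisting the system by $L$ tensors this bundle with $L^2$. For $d=5$, the covers are cut out by the Pfaffians of a section of
\[
\wedge^2N_1\otimes E\otimes(\det E)^{-1}
\]
by \cite{Cas}, and the twist tensors this bundle with $L$. In both cases the bundle is globally generated when $\deg L$ is large, and the Bertini theorems of \cite{CE,Cas} give a smooth curve with the prescribed system.

For $d=6$, a general section of $\Sym^2E\otimes N_1^\vee$ gives nine quadrics in each fiber $\PP^4$, and these have no common zero. So we cannot start from the bundles and choose general equations. We will go in the opposite direction. We start from the trivial cover, whose principal bundle is trivial, and add branch points until the bundle is the one we want.

\section{Proof}

In view of the preliminaries, what has to be shown is that every admissible $G$-bundle has a twist of the form $P(X)$. We first construct the covers of $\PP^1$ that will be grafted, and then study their effect on $Y$.

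\subsection{The setup.}\label{setup}
Let $z$ be the affine coordinate on $\PP^1$.

\begin{definition}
A cluster of weight $k$ is a cover $C\to\PP^1$ that is unbranched at $\infty$, together with a flat frame $e_\infty$ near $\infty$, such that $P(C)\otimes\OO(k)$ is trivial.
\end{definition}

For a cluster, $P(C)$ has a unique frame $s$ over $\C$ which near infinity has the form
\[
s=e_\infty\, z^{k\zeta}g(z),\qquad g(z)=1+\frac{\xi}{z}+O(z^{-2}).
\]
The function $g$ takes values in $G$, and it is holomorphic outside any disc that contains the branch points. We call $\xi\in\g$ the residue of the cluster. The trivial bundle on $\PP^1$ is rigid. Thus small deformations of a cluster are clusters, and $s$ depends holomorphically on parameters.

We use two operations on a cover $X\to Y$. Let $q$ be a point that is not a branch point, $z$ a coordinate centered at $q$, and $e$ a flat frame near $q$.

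\medskip

\textbf{Grafting.} For small $\varepsilon\neq 0$, replace the trivial cover of a disc around $q$ with the pullback of a cluster by $z\mapsto z/\varepsilon$, matching $e_\infty$ with $e$. The new bundle agrees with $P(X)$ outside the disc. Over the disc it has a frame that equals
\[
e\, z^{k\zeta}g(z/\varepsilon)\tag{2}
\]
near the boundary. This expression is holomorphic at $\varepsilon=0$. So the new bundles form a holomorphic family with central member $P(X)\otimes\OO(-kq)$. Its Kodaira--Spencer class is represented by the cocycle $\xi/z$ in the frame $e$.

\medskip

\textbf{Adding a handle.} For small $t\neq 0$, add the two branch points $z=\pm t$, both with monodromy $\tau$. The new bundle has a frame over the disc that equals
\[
e\,z^{\varpi_\tau}(1-t^2/z^2)^{\varpi_\tau/2}\tag{3}
\]
near the boundary. Again we get a holomorphic family. Its central member is obtained from $P(X)$ by replacing the frame $e$ with $e\,z^{\varpi_\tau}$.

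\subsection{Clusters.}
We show that clusters exist, and that there are enough of them. The second half of the next proof follows \cite{BP}.

\begin{lemma}\label{weightone}
There is a connected cluster of weight one.
\end{lemma}
\begin{proof}
The Hurwitz space of connected covers of $\PP^1$ with $2d(d-1)$ branch points is a connected manifold \cite{Ful}. Consider the conditions
\[
\VV_0(C)\cong\OO(-d)^{\oplus (d-1)},\qquad \VV_i(C)\cong\OO(-(d-1)(i+1))^{\oplus r_i}\quad (i\geqslant 1).
\]
Each holds on the complement of an analytic subset. By Grothendieck's theorem \cite{Gro}, $P(C)$ is induced by a cocharacter, and if all the conditions hold this cocharacter is $-\zeta$. It is therefore enough to satisfy each condition separately.

For $\VV_0$, start from the trivial cover. Choose disjoint sets $B_2,\dots,B_d$ of $d$ points each, and add a handle with monodromy $(1\,j)$ at each point of $B_j$. By (3), the limit of $\VV_0$ is the sheaf of sections $v$ of $V_0\otimes\OO$ such that $v_1-v_j$ vanishes on $B_j$ for all $j$. Since the $v_1-v_j$ are coordinates on $V_0$, this limit is $\OO(-d)^{\oplus(d-1)}$, and so are the nearby bundles.

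For $i\geqslant 1$, let $f:C_1\to\PP^1$ be a connected cover of genus one, unbranched at $\infty$. It has $2d$ branch points. Set $M=f^*\OO(1)$, so that $\omega_{C_1/\PP^1}\cong M^2$. The evaluation map
\[
H^0(M)\otimes\OO\to f_*M\cong (f_*\omega_{C_1/\PP^1})(-1)
\]
is killed by the trace to $\OO(-1)$, and it has rank $d-1$ at every point. Hence it maps onto $E(-1)$. It identifies each fiber of $C_1\subseteq\PP(E)$ with a hyperplane section of the elliptic normal curve $C_1\subseteq\PP(H^0(M))$. This curve is arithmetically Cohen--Macaulay, so its syzygies restrict isomorphically to those of every hyperplane section. Thus $N_i(-i-1)$ is trivial.

By Lemma \ref{syzygy}, the bundle $\VV_i(C_1)$ has a frame over $\C$ of the form $e_\infty z^{i+1}g_i(z)$, with $g_i(\infty)=1$. Graft $C_1$ onto the trivial cover at $d-1$ points. The computation (2), applied to $\VV_i$ alone, shows that $\VV_i$ tends to $V_i\otimes\OO(-(d-1)(i+1))$, as required.
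\end{proof}

\begin{lemma}\label{residues}
The residues of clusters span $\g$.
\end{lemma}
\begin{proof}
Let $\mathfrak a\subseteq\g$ be their span, and let $H\subseteq G$ be the stabilizer of $\mathfrak a$ under the adjoint action. Fix the cluster $C$ of Lemma \ref{weightone}. For any local flat frame $e$, write $s=e\Psi$, where $\Psi$ is a function with values in $G$.

We first show that $\Psi(a)\in H$ for every $a\in\C$ that is not a branch point. Take another cluster, with data $k'$, $g'$ and $\xi'$, and graft it onto $C$ at $a$ using $e$. For small $\varepsilon\neq 0$ the result is a cluster. Let $\Psi_\varepsilon$ and $\xi_\varepsilon$ be its data. They extend holomorphically to $\varepsilon=0$, and $\Psi_0=(z-a)^{k'\zeta}\Psi$. Near the boundary of the disc around $a$ we have
\[
\Psi_\varepsilon=(z-a)^{k'\zeta}\,g'\Big(\frac{z-a}{\varepsilon}\Big)\,h_\varepsilon(z),
\]
where $h_\varepsilon$ is holomorphic on the disc and $h_0=\Psi$. Consider
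\[
\Theta=\Psi_\varepsilon^{-1}\,\partial_\varepsilon\Psi_\varepsilon\big|_{\varepsilon=0}.
\]
This function does not depend on the flat frame. It is holomorphic at each branch point $x$ of $C$, because there $\Psi_\varepsilon$ is $(z-x)^{\varpi_\tau/2}$ times a holomorphic function with values in $G$. By the previous formula, it extends to the disc with a single simple pole at $a$, of residue $\Ad(\Psi(a)^{-1})\xi'$. At infinity it is $\partial_\varepsilon\xi_\varepsilon|_{\varepsilon=0}/z+O(z^{-2})$. The residue theorem gives
\[
\Ad(\Psi(a)^{-1})\xi'=\partial_\varepsilon\xi_\varepsilon\big|_{\varepsilon=0}\in\mathfrak a.
\]
Since the $\xi'$ span $\mathfrak a$, we get $\Psi(a)\in H$.

Next we show that $H=G$. Let $x$ be a branch point of $C$ and let $\tau$ be any transposition. Choose $e$ with monodromy $\tau$ at $x$, so that $\Psi=(z-x)^{\varpi_\tau/2}h(z)$ with $h$ holomorphic at $x$. Then
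\[
(z-x)\,\Psi'\Psi^{-1}=\frac{\varpi_\tau}{2}+(z-x)\Ad\big((z-x)^{\varpi_\tau/2}\big)(h'h^{-1})
\]
lies in $\operatorname{Lie}H$. The last term is $O(|z-x|^{1/2})$, since the eigenvalues of $\ad\varpi_\tau$ are at least $-1$. Letting $z\to x$, we find $\varpi_\tau\in\operatorname{Lie}H$. By Lemma \ref{generate}, $H=G$ and $\mathfrak a$ is an ideal.

Finally, we move the branch point $x$, as in the derivation of Schlesinger's equations. The function $\Psi^{-1}\partial_x\Psi$ is holomorphic on $\C$ except for a simple pole at $x$, of residue $-\Ad(h(x)^{-1})\varpi_\tau/2$. As before, this residue equals $\partial_x\xi$, which lies in $\mathfrak a$. So $\mathfrak a$ contains every $\varpi_\tau$, and a second application of Lemma \ref{generate} gives $\mathfrak a=\g$.
\end{proof}

\subsection{Limits.}
Fix a point $p\in Y$ and a coordinate $z$ centered at $p$. Let $X$ be a cover that is unbranched at $p$, with a flat frame $e$ near $p$.

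A surgery on $X$ consists of covers $X_t$, for small $t\neq 0$, and frames $\sigma_t$ of $P(X_t)$ over a fixed disc around $p$. We require that $X_t$ be unbranched at $p$, that it agree with $X$ outside the disc $|z|\leqslant 2|t|$, and that
\[
\sigma_t=e\,\varphi(t,z)\qquad\text{for }|z|>2|t|,
\]
where $\varphi$ is holomorphic with values in $G$, also at $t=0$. The limit of the surgery is the bundle $P_0$ obtained from $P(X)$ by replacing the frame $e$ with $\sigma_0=e\,\varphi(0,z)$.

The next lemma says that a twist of the limit is exactly the bundle of a cover.

\begin{lemma}\label{limit}
Let $P_0$ be the limit of a surgery, and let $L$ be any line bundle of sufficiently large degree. Then there are a value $t\neq 0$, a connected cover $X'$ that agrees with $X_t$ near $p$, and an isomorphism
\[
P(X')\cong P_0\otimes L^{-1}
\]
that sends $\sigma_t(p)$ to $\sigma_0(p)$ modulo $Z$.
\end{lemma}
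\begin{proof}
Set $T=H^1(Y,(\ad P_0)(-p))$. Let $q\neq p$ be a point at which $X$ is unbranched, equipped with a coordinate and a flat frame. A cluster with residue $\xi$ placed at $q$ defines a class in $T$ by (2). Under Serre duality, its pairing with
\[
\psi\in H^0(Y,(\ad P_0)^\vee\otimes\omega_Y(p))
\]
is $\langle\psi(q),\xi\rangle$. If $\psi\neq 0$, Lemma \ref{residues} allows us to make this pairing nonzero, with $q$ outside any given finite set. We may therefore choose clusters at distinct points whose classes span $T$. Doing so twice, we may assume that the classes still span $T$ when any one of them is removed.

Let $R$ be the sum of the chosen points, each counted with the weight of its cluster. If $\deg L$ is large, $L(-R)$ is very ample. Choose a reduced divisor in $|L(-R)|$ that avoids $p$, the support of $R$ and the branch points of $X$, and place the cluster of Lemma \ref{weightone} at each of its points. Let $n$ be the total number of clusters.

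Now perform the surgery and all the graftings in disjoint discs, with independent parameters $(t,\varepsilon_1,\dots,\varepsilon_n)$. This gives a holomorphic family, over a neighborhood of $0\in\C^{n+1}$, of $G$-bundles with the frame $\sigma_t(p)$ at $p$. The central member is $P_0\otimes L^{-1}$. Whenever all the parameters are nonzero, the member is the bundle of a connected cover.

Deformations of a bundle with a frame at $p$ are unobstructed, since $Y$ is a curve. So the central member has a semiuniversal deformation whose base is a neighborhood of $0\in T$. Our family is pulled back from it by a germ
\[
\Phi:(\C^{n+1},0)\to(T,0),
\]
and $d\Phi_0$ is the Kodaira--Spencer map. By construction, $d\Phi_0$ is surjective on each coordinate hyperplane. It follows that $\Phi^{-1}(0)$ is smooth and that it lies in no coordinate hyperplane. It therefore has a point with all coordinates nonzero, and this point gives the cover $X'$.
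\end{proof}

\subsection{Modifications.}
Let $P$ be a $G$-bundle on $Y$ and let $u\in P_p/Z$. We say that $(P,u)$ is attained if there are a cover $X$ unbranched at $p$, a line bundle $L$, and an isomorphism $P(X)\cong P\otimes L^{-1}$ that sends some flat frame at $p$ to $u$. We say that $P$ is attained if this holds for some $u$. Both notions are invariant under twisting.

\begin{lemma}\label{frames}
If $P$ is attained, then $(P,u)$ is attained for every $u\in P_p/Z$.
\end{lemma}
\begin{proof}
Suppose that $(P,u)$ is attained by the cover $X$ and the flat frame $e$. Take a cluster with data $k$, $g$ and $\xi$, and fix $w\neq 0$ so small that its branch points lie in $|z|<1/|w|$. Graft it onto $X$ at the point $z=-t$, with $\varepsilon=tw$. This is a surgery with
\[
\varphi(t,z)=(z+t)^{k\zeta}\,g\Big(\frac{z+t}{tw}\Big).
\]
Its limit is $P(X)\otimes\OO(-kp)$, and $\sigma_0(p)$ corresponds to $u$. The point $p$ lies outside a disc around $-t$ that contains the new branch points. Hence $e$ is still a flat frame of $X_t$ at $p$, and
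\[
e(p)=\sigma_t(p)\,g(1/w)^{-1}\quad\text{modulo }Z.
\]
By Lemma \ref{limit}, the pair $(P,u\,g(1/w)^{-1})$ is attained.

The function $w\mapsto g(1/w)^{-1}$ is a holomorphic curve through $1\in G$, with tangent vector $-\xi$. By Lemma \ref{residues} and the inverse function theorem, products of finitely many such curves fill a neighborhood of $1$. As $G$ is connected, each of its elements is a product of elements of this neighborhood.
\end{proof}

\begin{lemma}\label{hecke}
Let $P$ be attained, let $\sigma$ be a frame of $P$ near $p$, and let $\mu\in\g$ be conjugate to $\varpi_\tau$. Then the bundle obtained from $P$ by replacing $\sigma$ with $\sigma z^\mu$ is attained.
\end{lemma}
\begin{proof}
Multiplying $\sigma$ by a constant, we may assume that $\mu=\varpi_\tau$. By Lemma \ref{frames}, after a twist we may assume that $P=P(X)$ and that $\sigma=eh$, where $e$ is a flat frame and $h(0)\in Z$. Write $h=h(0)\exp(z\eta(z))$. The eigenvalues of $\ad\varpi_\tau$ are at most $1$, so
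\[
z^{-\varpi_\tau}hz^{\varpi_\tau}=h(0)\exp\big(z\Ad(z^{-\varpi_\tau})\eta\big)
\]
extends holomorphically to $p$ with values in $G$. Thus $\sigma z^{\varpi_\tau}$ and $e\,z^{\varpi_\tau}$ define the same bundle. By (3), this bundle is the limit of the surgery that adds a handle at $p$, and Lemma \ref{limit} applies.
\end{proof}

\subsection{Existence of covers.}
We can now reach every admissible bundle.

\begin{theorem}\label{principal}
Let $P$ be an admissible $G$-bundle on $Y$. For every line bundle $L$ of sufficiently large degree, there is a connected cover $X$ with $P(X)\cong P\otimes L^{-1}$.
\end{theorem}
\begin{proof}
It suffices to show that $P$ is attained, for then we may apply Lemma \ref{limit} to the constant surgery.

Since $\operatorname{Pic}^0(Y)$ is divisible, after a twist of degree zero we may assume that $\det\VV_0(P)$ is trivial on $Y\setminus\{p\}$. Over this affine curve $P$ reduces to the connected semisimple group $G'$, so it is trivial there \cite{Har,DS}. Fix a maximal torus containing $t^{\varpi}$, where $\varpi=\varpi_\tau$, and let $W$ be the Weyl group. By the Cartan decomposition, $P$ is obtained from the trivial bundle by replacing some frame $\sigma$ near $p$ with $\sigma z^\mu$, for a cocharacter $\mu$ of the torus. The class of $P$ is the image of $-\mu$ in $\pi_1(G)$. As $P$ is admissible, $\mu$ lies in the lattice generated by $\varpi$ and the coroots.

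This lattice is generated by the orbit $W\varpi$. Indeed, $\varpi$ acts nontrivially on each simple factor of $\g$, with eigenvalues in $\{-1,0,1\}$. So each factor has a long root $\alpha$ with $\alpha(\varpi)=1$, namely the highest root for a suitable ordering. Then $\alpha^\vee=\varpi-s_\alpha\varpi$, and the orbit of $\alpha^\vee$ generates the coroot lattice of that factor.

The sum of the elements of $W\varpi$ is central, so it is a positive rational multiple of $\zeta$. Adding to $\mu$ a large and divisible multiple of this sum, we may write
\[
\mu+k\zeta=\mu_1+\cdots+\mu_n
\]
with $k\in\Z$ and $\mu_j\in W\varpi$. The trivial bundle is attained by the trivial cover. Applying Lemma \ref{hecke} $n$ times, we see that the bundle with frame $\sigma z^{\mu_1}\cdots z^{\mu_n}=\sigma z^{\mu+k\zeta}$ is attained. This bundle is $P\otimes\OO(-kp)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
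Lemma \ref{dictionary}, Theorem \ref{principal} and Lemma \ref{syzygy} show that (a) implies (c). Clearly (c) implies (b). Finally, (b) implies (a) by Lemmas \ref{syzygy}, \ref{necessary} and \ref{dictionary}, because admissibility is invariant under twisting.
\end{proof}

\begin{proof}[Proof of Theorem \ref{single}]
The condition is necessary, since $\deg N_i$ is a multiple of $m_i$. If it holds, we may tensor $F$ with a line bundle so that $m_i$ divides its degree. Then $\det F\cong A^{\otimes m_i}$ for some line bundle $A$. Set
\[
E=A\oplus\OO^{\oplus(d-2)},\qquad N_i=F,\qquad N_j=A^{\oplus m_j}\oplus\OO^{\oplus(r_j-m_j)}\quad (j\neq i).
\]
If $d$ is even, give $N_\ell$ the hyperbolic form, for which $\OO^{\oplus m_\ell}$ is Lagrangian. This system is admissible, and Theorem \ref{main} applies.
\end{proof}

\subsection{Examples.}\label{examples}
We end with three examples. The first shows that the bundles of a cover can behave in unrelated ways, and the other two show that the parity condition and the twist are both needed.

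Let $Y$ have genus at least two and let $d=7$. Choose stable bundles $E$ and $N_2$ of ranks $6$ and $35$ with trivial determinant. Let $N_1$ be any bundle of rank $14$ with trivial determinant, for instance a sum of line bundles whose degrees are far apart. By Theorem \ref{main}, there is a smooth connected cover whose Tschirnhausen bundle and second syzygy bundle are stable, while its bundle of quadrics is as unstable as we like. The roles of the three bundles may be permuted.

Next let $Y=\PP^1$ and $d=6$. Suppose that $\det E=\OO(2a)$, and consider
\[
N_2=\OO(a-1)\oplus\OO(a)^{\oplus 14}\oplus\OO(a+1).
\]
This bundle has the right determinant, and it carries a nondegenerate symmetric form with values in $\det E$. Any $G$-bundle giving rise to it is induced by a cocharacter, and the weights of that cocharacter on the subspace $\Lambda_0$ in the proof of Lemma \ref{dictionary} add up to $-8a\pm1$. So condition (3) of Definition \ref{admissible} fails for every choice of the form. No twist of $N_2$ is the second syzygy bundle of a simply branched cover of degree six.

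Finally, let $Y=\PP^1$ and $E=\OO(n)\oplus\OO^{\oplus(d-2)}$. Suppose that $E\otimes\OO(dk)$ is the Tschirnhausen bundle of a connected cover $f:X\to\PP^1$. Then $\omega_{X/\PP^1}\otimes f^*\OO(-n-dk)$ has a nonzero section. Comparing degrees gives
\[
d(n+dk)\leqslant\deg\omega_{X/\PP^1}=2n+2d(d-1)k,
\]
that is, $k\geqslant n/d$. Hence the lower bound on $\deg L$ in Theorem \ref{main} cannot be chosen independently of the system.

\end{document}
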